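# PSPACE-completeness of Bayesian bandits, stochastic scheduling and stochastic knapsack

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the complexity of the finite-horizon Bayesian bandit problem with independent Bernoulli arms. Comparing the optimal expected reward with a threshold is PSPACE-complete, and so is deciding whether a given arm is an optimal first pull. This includes pure exploration with unit costs, whose hardness was left open by Madani, Lizotte and Greiner in 2004. The proof perturbs an instance in which many policies are tied and reads a hard optimization problem off the change in value. The same method shows PSPACE-completeness for minimizing expected total completion time on two machines and for adaptive stochastic knapsack with unit values.

## 1 Introduction

Sequential choice among independent random alternatives has been studied since Thompson [21] and Robbins [19]. In the Bayesian bandit problem, a gambler repeatedly pulls one of several arms whose unknown success probabilities are drawn from known priors [2]. In stochastic scheduling, jobs of random length are started one after another [22]. In stochastic knapsack, items of random size are packed until the capacity is exceeded [7].

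Each problem has special cases in which a simple priority rule is optimal. The best known is Gittins' index rule for an infinite horizon with geometric discounting [9]. For a finite horizon, dynamic programming takes exponential time, and the problem is commonly regarded as intractable. Explaining this by a lower bound is difficult, because the alternatives interact only through a shared budget. There is no graph or precedence relation in which to encode a formula.

We make two contributions. We give a method for proving PSPACE-hardness in models with this little structure, and we use it to classify all three problems.

The method resembles an argument of Baier, Funke, Jantsch, Piribauer and Ziemek [1]. To show that cost-minimal probabilistic causes are PP-hard to evaluate, they construct two almost identical Markov chains with a common optimal solution. The difference of the two optimal values then reveals a probability that is hard to compute. Our comparison uses a *baseline* instance whose items are identically distributed. Its optimal policies agree on *when* to take a new item, but are indifferent about *which* one to take. A small perturbation breaks these ties, so the difference of the optimal values is itself the optimum of an online assignment problem. We show that the perturbation can be chosen to make that problem PSPACE-hard.

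| problem | earlier lower bounds | this paper |
|---|---|---|
| Bernoulli bandit, total reward | for extensions, e.g. restless arms [18] | PSPACE-complete (4.2) |
| Bernoulli bandit, pure exploration | NP-hard with non-uniform costs [14] | PSPACE-complete with unit costs (4.2) |
| expected total completion time, two machines | value is #P-hard [12] | PSPACE-complete (4.5) |
| adaptive stochastic knapsack | NP-hard; PSPACE-hard variants [6,7] | PSPACE-complete with unit values and unary data (4.7) |

*Fig. 1. Overview. Each new result holds for the optimal value and for the optimal first move.*

Figure 1 lists the results. All reductions are polynomial-time many-one reductions. Proofs that are only sketched in the main text are given in full in the appendix.

**Related Work.** Papadimitriou and Tsitsiklis [18] proved PSPACE-hardness for restless bandits, whose arms also change while they are not pulled. For ordinary Bayesian arms with a finite horizon, constant-factor approximations are known [11], but we know of no earlier hardness proof. Madani, Lizotte and Greiner [13,14] studied the pure-exploration version. They placed it in PSPACE, proved NP-hardness for non-uniform costs, and asked about unit costs.

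The complexity of minimizing expected total completion time on identical machines has been a question since the 1980s. Moseley, Pruhs, Uetz and Zhou [15] recently showed that the optimal value is #P-hard, also by comparing two nearby instances. The optimal policy in their instances is a simple list policy, and they describe their result as a partial answer to whether optimal policies are hard to compute. Hwang [12] obtained #P-hardness on two machines. Both results need only two-point distributions, whereas our distributions have polynomially large supports.

Adaptive stochastic knapsack is due to Dean, Goemans and Vondrák [7]. Approximation schemes exist if the capacity may be slightly exceeded [3]. To our knowledge, the PSPACE-hardness results for related packing problems [6] do not cover the basic problem with one dimension and deterministic values.

Our assignment problem is a variant of online stochastic matching, which was proved PSPACE-hard by Papadimitriou, Pollner, Saberi and Wajc [17]. Proposition 3.4 adapts their reduction, with one item per literal and rare requests for clauses, to arrival processes that the reduction cannot choose freely. The expansion in Theorem 3.6 is a finite, quantitative form of Danskin's theorem [5].

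## 2 Preliminaries

**Markov chains.** A Markov chain $M=(S,s_0,\mathbf P)$ is here finite and acyclic, with rational probabilities and with all states reachable from $s_0$. We allow $\sum_{s'}\mathbf P(s,s')<1$. With the missing probability the run ends in $s$.

**Selection models.** A *selection model* consists of items $1,\dots,n$, a finite set $X$ of types, a finite set $\Pi$ of policies, and a payoff $f\colon\Pi\times X^n\to\mathbb Q$. Each policy $\pi$ has a set $\mathrm{first}(\pi)$ of items that it selects in its first move. In our applications $\Pi$ is the set of deterministic adaptive policies, and $\Pi$ and $f$ are given implicitly. Randomized policies are mixtures of deterministic ones and cannot do better.

An *instance* specifies rational distributions $\mu_1,\dots,\mu_n$ on $X$. For independent $x_i\sim\mu_i$, put
$$J(\pi)=\mathbb E\,f(\pi,x_1,\dots,x_n),\qquad V=\max_\pi J(\pi).$$
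The *value problem* asks whether $V$ is at least a given rational. The *first-move problem* asks whether $1\in\mathrm{first}(\pi)$ for some optimal $\pi$.

**Stochastic formulas.** A *stochastic formula* [16] is a CNF formula over an ordered list of variables, each of which is existential or random. The variables are set in order. A player chooses the existential ones, and fair coins decide the random ones. The *value* is the maximal probability of satisfying the formula.

**Theorem 2.1 ([20], see also [4]).** *For every $L\in\mathrm{PSPACE}$ there is a polynomial-time map from words $u$ to stochastic formulas whose value is $1$ if $u\in L$ and at most $1/2$ otherwise.*

This is $\mathrm{IP}=\mathrm{PSPACE}$ with public coins and perfect completeness [8,10]. The verifier's final check is written in CNF using additional existential variables.

## 3 Ties

This section defines the assignment problem and shows how it arises from perturbing a selection model. Throughout, $1/q\ge4$ and $T\ge2$ are integers.

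### 3.1 Assignments along a Markov chain

**Definition 3.1 ($(q,T)$-chain).** Let $M$ be a Markov chain whose states have *levels* in $\mathbb N$ that never decrease along transitions. Let some states of level at most $T$ be *marked*, and let $N_t$ count the marked states of level $t$ on the run. Then $M$ is a *$(q,T)$-chain for $n$ items* if:

1. $s_0$ has level $0$, and all states of level $0$ are marked;
2. every run has at most $n$ states, of which at most $n-T$ have level at most $T$;
3. for $1\le t\le T$, conditioned on any sequence of visited states of level below $t$,
$$\Pr(N_t\ge1)\ge q-2q^2\qquad\text{and}\qquad\mathbb E\,N_t\le q.$$

**Example 3.2.** The *renewal chain* has states $0,\dots,T$, initial state $0$, and $\mathbf P(t,t+k)=q(1-q)^{k-1}$ for $1\le k\le T-t$. State $t$ is marked and has level $t$. Each state $t\ge1$ is visited independently with probability $q$. This is therefore a $(q,T)$-chain for $2T+1$ items.

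**Definition 3.3 (Rule).** A *rule* $\sigma$ assigns a previously unused item to each state of the run. Its choice may be random, and may depend on the states visited so far and on its earlier choices. Let $a_\sigma(i,s)$ be the probability that $s$ is visited and receives item $i$. Given weights $w(i,t)$, the *reward* of $\sigma$ is
$$\mathrm{rew}(\sigma)=\sum_i\ \sum_{s\text{ marked}}a_\sigma(i,s)\,w(i,\mathrm{level}(s)).$$
A rule is *early* if it assigns item $1$ on level $0$ with probability $1$, and *late* if it does so with probability $0$.

**Proposition 3.4.** *Let $L\in\mathrm{PSPACE}$. From a word $u$ one can compute in polynomial time $1/q$ and $T$ in unary, a rational $\vartheta$, and weights $w(i,t)\in[0,1/q]$ that vanish for $i>T$, such that in every $(q,T)$-chain:*

1. *some deterministic rule has reward at least $\vartheta-\frac1{16}$, and every late rule has reward at most $\vartheta+\frac1{16}$;*
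2. *if $u\in L$, some deterministic rule has reward at least $\vartheta+\frac3{16}$;*
3. *if $u\notin L$, every early rule has reward at most $\vartheta-\frac3{16}$.*

*Proof (sketch).* There is one item for each literal of a stochastic formula, and a literal is true if its item is kept. Each item can be spent for a reward in its own block of levels. A long block almost certainly contains a visit to a marked state, so the rule decides. A shorter block does so with probability about $1/2$ and simulates a coin. The last levels test the clauses. They are hit so rarely that the tests hardly interfere with each other. Item $1$ chooses between the formula of Theorem 2.1 and a lottery of value $3/4$. ∎

### 3.2 Perturbing a baseline

Fix a selection model and a distribution $\mu$ on $X$. The *baseline* is the instance with $\mu_i=\mu$ for all $i$. Write $J_0$ and $V_0$ for its expected payoffs and its value. Let $J_{i,x}(\pi)$ be the expected payoff when item $i$ has type $x$ and all other types are drawn from $\mu$.

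**Definition 3.5 (Tie).** A *tie* consists of a baseline, a $(q,T)$-chain for its $n$ items, and a function $R\colon S\times X\to\mathbb Q$ with the following properties.

1. For every baseline-optimal policy $\pi$ there is a rule $\sigma$ that assigns exactly the items $\mathrm{first}(\pi)$ on level $0$ and satisfies
$$J_{i,x}(\pi)-V_0\le\sum_s a_\sigma(i,s)R(s,x)\qquad\text{for all }i,x.\tag{3.1}$$
2. For every deterministic rule $\sigma$, some baseline-optimal policy satisfies (3.1) with equality.
3. For every $t\in\{0,\dots,T\}$ there is a *probe* $d_t\in\mathbb Q^X$ with $\sum_xd_t(x)=0$ and
$$\sum_xd_t(x)R(s,x)=\begin{cases}1&\text{if $s$ is marked and has level }t,\\0&\text{otherwise.}\end{cases}$$

The states describe the situations in which an optimal policy takes a new item, and $R(s,x)$ is the effect of that item having type $x$. A probe changes the distribution of an item in a way that matters, to first order, on just one level.

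A class of selection models *has efficient ties* if, given $1/q$ and $T$ in unary, one can compute the following in polynomial time:

- a model of the class, together with a tie and $V_0$;
- a bound $B\ge1$ on $|f|$;
- a rational $\gamma>0$ such that $J_0(\pi)\le V_0-\gamma$ for every $\pi$ that is not baseline-optimal.

The probes can then be found by solving linear equations.

**Theorem 3.6.** *If a class of selection models has efficient ties, then its value problem and its first-move problem are PSPACE-hard. In the constructed instances, either all optimal policies select item $1$ in their first move or none does.*

*Proof.* Let $L\in\mathrm{PSPACE}$ and let $u$ be a word. Take $q,T,\vartheta,w$ from Proposition 3.4 and compute a tie for $q$ and $T$. Put
$$e_i=\sum_{t=0}^Tw(i,t)\,d_t,\qquad\lambda=\frac1{|X|\,(1+\max_{i,x}|e_i(x)|)},\qquad\varepsilon=\frac{\min(\gamma,\lambda)}{96Bn^2}.$$
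Each $\nu_i(x)=1/|X|+\lambda e_i(x)$ is a distribution on $X$. The reduction outputs the instance
$$\mu_i=(1-\varepsilon)\mu+\varepsilon\nu_i.$$
In other words, each item is independently *perturbed* with probability $\varepsilon$, and a perturbed item draws its type from $\nu_i$.

Some item is perturbed with probability at most $n\varepsilon$. Hence $|J(\pi)-J_0(\pi)|\le2Bn\varepsilon<\gamma/2$ for all $\pi$, and every optimal policy is baseline-optimal.

The probability that exactly item $i$ is perturbed differs from $\varepsilon$ by at most $n\varepsilon^2$. Two or more items are perturbed with probability at most $n^2\varepsilon^2/2$. For baseline-optimal $\pi$ this gives
$$\Big|J(\pi)-V_0-\varepsilon\sum_{i,x}\nu_i(x)\big(J_{i,x}(\pi)-V_0\big)\Big|\le3Bn^2\varepsilon^2\le\frac{\varepsilon\lambda}{32}.\tag{3.2}$$

For every rule, $\sum_ia_\sigma(i,s)$ is the probability $\Pr(\lozenge s)$ of visiting $s$. By the definition of probes,
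$$\sum_{i,x}\nu_i(x)\sum_sa_\sigma(i,s)R(s,x)=c+\lambda\,\mathrm{rew}(\sigma),\tag{3.3}$$
where $c=\frac1{|X|}\sum_{s,x}\Pr(\lozenge s)R(s,x)$ is independent of $\sigma$ and computable in polynomial time.

Normalize payoffs by $\tilde J(\pi)=(J(\pi)-V_0-\varepsilon c)/(\varepsilon\lambda)$. Let $\pi^*$ be any optimal policy, and let $\sigma^*$ be its rule from Definition 3.5(1). This rule is early if $1\in\mathrm{first}(\pi^*)$ and late otherwise. By (3.1)–(3.3) and Definition 3.5(2),
$$\max_{\sigma\text{ deterministic}}\mathrm{rew}(\sigma)-\tfrac1{32}\ \le\ \tilde J(\pi^*)\ \le\ \mathrm{rew}(\sigma^*)+\tfrac1{32}.$$

If $u\in L$, then $\tilde J(\pi^*)\ge\vartheta+\frac5{32}$. Thus $\mathrm{rew}(\sigma^*)\ge\vartheta+\frac18$, so $\sigma^*$ is early.

If $u\notin L$, then $\tilde J(\pi^*)\ge\vartheta-\frac3{32}$. Thus $\mathrm{rew}(\sigma^*)\ge\vartheta-\frac18$, so $\sigma^*$ is late and $\tilde J(\pi^*)\le\vartheta+\frac3{32}$.

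Therefore $u\in L$ if and only if $1\in\mathrm{first}(\pi^*)$, and also if and only if
$$V\ge V_0+\varepsilon c+\varepsilon\lambda(\vartheta+\tfrac18).$$
In both cases $V$ is at distance at least $\varepsilon\lambda/32$ from this threshold. ∎

In particular, unless $\mathrm P=\mathrm{PSPACE}$, no algorithm can execute an optimal policy in polynomial time per move.

## 4 Complexity of optimal policies

In this section all distributions are given as explicit tables. Each of the three models has a decision tree of polynomial depth and polynomial branching. If the value of each node is multiplied by the probability of its history, all numbers have a common denominator of polynomial length. A depth-first evaluation thus solves both decision problems in PSPACE. It remains to construct efficient ties.

### 4.1 Bayesian bandits

**Definition 4.1 (Bernoulli bandit).** Arm $i$ has a hidden bias $x_i\in[0,1]$, drawn once from its prior $\mu_i$. In each step $t=0,\dots,T$ the policy pulls an arm, based on the outcomes seen so far. Given the biases, each pull of arm $i$ independently succeeds with probability $x_i$. A success in step $t$ pays $\alpha_t\ge0$, and the payoff is the expected total payment. The horizon $T$ is given in unary.

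The classical problem has $\alpha=(1,\dots,1)$. The choice $\alpha=(0,\dots,0,1)$ asks for the best arm after $T$ trials, which is the unit-cost problem of [13,14].

**Theorem 4.2.** *Fix rational weights $\alpha_0,\dots,\alpha_T\ge0$ with $\alpha_T>0$ for every $T$, computable in time polynomial in $T$. The value problem and the first-move problem for Bernoulli bandits with these weights are PSPACE-complete.*

*Proof (sketch).* In the baseline, each arm has bias $1$ or $(1-q)/(1+q)$, with equal probability. The optimal policies are exactly those that keep an arm until it fails and then take a new one. Up to a discount factor, the steps at which new arms are taken follow the renewal chain. The effect of taking an arm of bias $x$ in step $t$ is a polynomial in $x$ of degree exactly $T-t+1$. These degrees are distinct and positive, so probes exist. ∎

**Remark 4.3.** The theorem covers geometric weights $\alpha_t=\beta^t$ cut off at the horizon. Without the cutoff, the effects for different steps are multiples of a single function of $x$. Probes then do not exist, in agreement with Gittins' theorem [9].

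### 4.2 Scheduling on two machines

**Definition 4.4 (Two-machine scheduling).** Job $i$ has a positive integer length $x_i\sim\mu_i$, with lengths written in unary. At each integer time the policy sees which jobs have finished and may start jobs on free machines. There are two identical machines and no preemption. The payoff is $-\sum_iC_i$, where $C_i$ is the completion time of job $i$. The first move consists of the jobs started at time $0$.

A policy may leave a machine idle. We only exclude leaving both idle while jobs remain, which is never optimal. Allowing real start times changes nothing: since lengths are integers, rounding all start times down preserves feasibility and requires no additional information.

**Theorem 4.5.** *The value problem and the first-move problem for two-machine scheduling are PSPACE-complete.*

*Proof (sketch).* A baseline job has length $2$ with probability $q/2$ and length $1$ otherwise. The optimal policies are those that do not idle. When a job starts, the state records the number of unstarted jobs and the status of the other machine. Lengthening the job delays later jobs until it is so long that they all fit on the other machine. This breakpoint distinguishes the states that have to be distinguished, and so yields a triangular system for the probes. ∎

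### 4.3 Stochastic knapsack

**Definition 4.6 (Stochastic knapsack).** Item $i$ has a non-negative rational value and a positive integer size $x_i\sim\mu_i$. The policy inserts items one at a time and learns each size on insertion. The process ends when the capacity is reached or exceeded, or when no item remains. The payoff is the total value of the items that fit.

Here the probes have bounded entries, which gives a stronger conclusion.

**Theorem 4.7.** *The value problem and the first-move problem for stochastic knapsack are PSPACE-complete, even if all values are $1$ and all sizes and probabilities are written in unary. Unless $\mathrm P=\mathrm{PSPACE}$, the optimal value has no fully polynomial-time approximation scheme.*

*Proof.* Take capacity $T+1$, $n=2T+1$ items of value $1$, and $X=\{1,\dots,T+2\}$. Let $\mu(x)=q(1-q)^{x-1}$ for $x\le T+1$, with the remaining mass on $T+2$.

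In the baseline, the capacity used before each insertion follows the renewal chain, and policies are exactly its deterministic rules. With capacity $b$ left, every policy fits $qb$ more items in expectation. So all policies are baseline-optimal, $V_0=q(T+1)$, and we may take $\gamma=1$ and $B=n$. The size of an item has no influence before it is inserted. Hence (3.1) holds with equality for
$$R(t,x)=[x\le b]\big(1+q(b-x)\big)-qb,\qquad b=T+1-t.$$

To construct the probe for level $t_0$, let $b_0=T+1-t_0$. Put $D(b_0)=1$, put $D(b)=-q(1-q)^{b-b_0-1}$ for $b_0<b\le T+1$, and put $D(b)=0$ otherwise. Define $d_{t_0}(x)=D(x)-D(x-1)$. Its entries sum to $D(T+2)-D(0)=0$. For $b=T+1-t$, summation by parts gives
$$\sum_xd_{t_0}(x)R(t,x)=D(b)+q\sum_{j<b}D(j)=[b=b_0].$$
We thus have efficient ties, and Theorem 3.6 applies.

Since $|d_t(x)|\le2$, both $1/\lambda$ and $1/\varepsilon$ are polynomially bounded. As $V\le n$, an approximation with relative error $\varepsilon\lambda/(64n)$ decides the threshold question. This rules out a fully polynomial-time approximation scheme.

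Finally, round each $\mu_i$ to a distribution with denominator $N$, changing every probability by at most $1/N$. Each $J(\pi)$ changes by at most $2Bn|X|/N$, which is below $\varepsilon\lambda/64$ for a polynomially bounded $N$. In the proof of Theorem 3.6, the threshold has margin $\varepsilon\lambda/32$. The same estimates show that a baseline-optimal policy with the wrong decision on item $1$ loses at least $\varepsilon\lambda/16$. Rounding therefore preserves both answers. ∎

## 5 Conclusion

We turned the comparison of two nearby instances into a method for proving PSPACE-hardness, by choosing one instance with many tied optimal policies. This determines the complexity of optimal values and optimal first moves for finite-horizon Bernoulli bandits, two-machine stochastic scheduling and stochastic knapsack.

The probes need distributions with many free parameters. Our proofs therefore do not cover Beta priors or two-point job lengths. For bandits and scheduling the perturbations may be exponentially small, so these two results concern exact optimization and do not exclude approximation schemes.

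## 6 Appendix

### Proof of Proposition 3.4

**The formula.** Start with the formula that Theorem 2.1 assigns to $u$. Put a new existential variable in front and two new random variables at the end, and call the variables $y_1,\dots,y_\ell$. Add the literal $y_1$ to every old clause, and add the clause $\neg y_1\vee y_{\ell-1}\vee y_\ell$. Let the result have $m$ clauses and $\ell'$ random variables.

Write $W(y_1,\dots,y_j)$ for the value after the first $j$ variables have been fixed. Then $W(1)=3/4$. Moreover, $W(0)=1$ if $u\in L$, and $W(0)\le1/2$ otherwise.

**The weights.** Items $1,\dots,2\ell$ are the literals $y_1,\neg y_1,\dots,y_\ell,\neg y_\ell$. All further items are *dummies*. The positive literal of a random variable is a *chance literal*, and every other literal is a *choice literal*. The *tests* are the $m$ clauses, viewed as sets of literals, together with two copies of each set $\{y_j,\neg y_j\}$. Put
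$$r=m+2\ell,\qquad F=m+3\ell,\qquad q=\frac1{48F^2},\qquad\vartheta=F+\frac{\ell'}2-\frac14.$$
Let $a$ be the least integer with $(1-q)^a\le1/2$. Then $a\le1/q$.

Give the literals consecutive blocks of levels, in the order above. The block of $y_1$ is level $0$. Every other choice literal gets $2/q^2$ levels, and every chance literal gets $a$ levels. After the blocks, each of the $r$ tests gets one level. Let $T$ be the last level. It is polynomially bounded and at least $2\ell$.

On the levels of its own block, a literal $v$ has weight $c_v$, where $c_v=2$ for chance literals and $c_v=1$ for choice literals. On the level of a test, the literals of that test have weight $1/q$. All other weights are $0$.

**Hitting the blocks.** Call a set of levels *hit* if the run visits a marked state in it. Conditioned on the earlier levels, including the choices of the rule there, a level $t\ge1$ is missed with probability between $1-q$ and $1-q+2q^2$.

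The block of $y_1$ is always hit. The block of any other choice literal is missed with probability at most $(1-q/2)^{2/q^2}\le e^{-1/q}\le q$. For the block of a chance literal, the conditional probability of a miss lies between
$$(1-q)^a\ge\tfrac12-\tfrac q2\qquad\text{and}\qquad(1-q)^a+2aq^2\le\tfrac12+2q.\tag{6.1}$$
For a random variable $y_j$, let $h_j\in\{0,1\}$ indicate that the block of the literal $y_j$ is hit. The sum $H$ of these indicators satisfies $|\mathbb EH-\ell'/2|\le2q\ell$.

Given a rule, let $z_v=0$ if literal $v$ is assigned to a marked state of its own block, and $z_v=1$ otherwise. Let $\mathrm{cov}(z)$ count the tests that contain a literal $v$ with $z_v=1$. Put
$$G=\sum_vc_v(1-z_v)+\mathrm{cov}(z).$$
The first term is exactly the weight collected in the blocks.

**Upper bounds.** A test on level $t$ yields weight at most $N_t/q$, and yields nothing unless $\mathrm{cov}(z)$ counts it. Since $z$ is determined before the tests, Definition 3.1(3) gives $\mathrm{rew}(\sigma)\le\mathbb EG$.

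Now split $G$ into three kinds of terms.

- Each variable contributes $(1-z_{y_j})+(1-z_{\neg y_j})+2\max(z_{y_j},z_{\neg y_j})$. This is $3$ if $z_{y_j}\ne z_{\neg y_j}$ and $2$ otherwise.
- Each random variable contributes a further $1-z_{y_j}\le h_j$.
- Each clause contributes at most $1$.

Hence $G\le F+H$. Define an assignment by $y_j=z_{y_j}$ for existential variables and $y_j=1-h_j$ for random ones. If $G=F+H$, then $z$ gives every literal its truth value under this assignment, and all clauses are satisfied. Since $G$ is an integer,
$$G\le F+H-1+W(y_1,\dots,y_\ell).$$
Fixing an existential variable cannot increase $W$. By (6.1), fixing a random variable increases its conditional expectation by at most $2q$. So if $y_1=b$ almost surely, then
$$\mathrm{rew}(\sigma)\le F+\tfrac{\ell'}2-1+W(b)+4q\ell\le\vartheta+W(b)-\tfrac34+\tfrac1{16}.$$
Late rules have $b=1$ and early rules have $b=0$. This proves both upper bounds.

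**Lower bounds.** Fix a deterministic strategy for the existential variables, and again set $y_j=1-h_j$ for the random ones. Consider the following deterministic rule.

- At the first marked state in the block of $v$, assign $v$ if it is a chance literal or a false choice literal. The truth value of a choice literal is known when its block begins.
- At the first marked state after the blocks, assign an unused literal of the corresponding test, if there is one.
- In all other cases on levels up to $T$, assign a dummy. On higher levels assign any unused item.

There are enough dummies by Definition 3.1(2), because $T\ge2\ell$.

Conditioned on the blocks, a given test level is the first one to be hit with probability at least $(1-q)^r(q-2q^2)\ge q(1-(r+2)q)$. Therefore $\mathrm{rew}(\sigma)\ge\mathbb EG-r(r+2)q$.

Let $Z$ be the number of clauses violated by $y_1,\dots,y_\ell$. With probability at least $1-2\ell q$ the blocks of all choice literals are hit, and then $G=F+H-Z$. In every case $G\ge0$ and $F+H-Z\le F+\ell$. It follows that
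$$\mathrm{rew}(\sigma)\ge\vartheta+\tfrac14-\mathbb EZ-q\big(2\ell+2\ell(F+\ell)+r(r+2)\big).$$
Each of $4\ell$, $2\ell(F+\ell)$ and $r(r+2)$ is at most $F^2$, and $3F^2q=\frac1{16}$.

A strategy with $y_1=1$ can violate only the added clause. By (6.1) it has $\mathbb EZ\le(\frac12+2q)^2\le\frac14+2q\ell$, so the reward is at least $\vartheta-\frac1{16}$. If $u\in L$, some strategy has $Z=0$ for all outcomes, and its reward is at least $\vartheta+\frac3{16}$. ∎

### Proof of Theorem 4.2

Put
$$\theta=\frac{1-q}{1+q},\qquad\rho=\frac{1+\theta}2=\frac1{1+q}.$$
Then $\theta=\rho(1-q)$ and $(1-\theta)/2=\rho q$. Take $n=2T+1$ arms and $X=\{\theta\}\cup\{j/(T+1):0\le j\le T+1\}$. Let $\mu$ be uniform on $\{\theta,1\}$, and call an arm of bias $\theta$ *bad*.

A policy is *regular* if it repeats the current arm after every success and takes a never-pulled arm after every failure. This is a version of the play-the-winner rule [19].

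**Claim.** The baseline-optimal policies are exactly the regular ones.

*Proof of the claim.* Fix a policy and a step $t$. Let $\omega$ be a sequence of outcomes for the steps before $t$, with $N$ failures, and put $P(\omega)=\theta^{t-N}(1-\theta)^N$. The sequence determines the arms pulled so far and the arm $A$ pulled in step $t$.

By independence of the arms, $\Pr(\omega\text{ occurs and }A\text{ is bad})$ is $P(\omega)$ times one factor per arm:

- $1/2$ for the arm $A$;
- $1/2$ for every other arm that has failed;
- $(1+\theta^{-k})/2\ge1$ for every other arm with $k$ successes and no failure.

At most $N$ arms have failed, so
$$\Pr(\omega\text{ occurs and }A\text{ is bad})\ge2^{-N-1}P(\omega).\tag{6.2}$$
Equality holds exactly when $A$ has never failed and every other pulled arm has failed exactly once. Regular policies always achieve equality.

Summing (6.2) over $\omega$ shows that the arm of step $t$ is bad with probability at least $\rho^t/2$. So step $t$ succeeds with probability at most $1-q\rho^{t+1}$. Regular policies attain this bound in all steps simultaneously and are therefore optimal.

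Now let a policy deviate from regularity for the first time after a sequence $\omega$ of length $t\le T$. We find a sequence of length $T$ for which (6.2) is strict. There are two kinds of deviation.

- The policy selects an arm that has failed. If $t=T$, take $\omega$. Otherwise extend $\omega$ by failures, so that this arm fails twice.
- The policy selects a new arm after a success. If $t=T$, take $\omega$, as the abandoned arm has not failed. Otherwise extend $\omega$ by successes. Then two pulled arms have never failed, and one of them is not selected in step $T$.

All sequences have $P(\omega)>0$, and $\alpha_T>0$. So the policy is not optimal. This proves the claim.

**The tie.** For a regular policy, the outcomes before a new arm is taken are determined by the steps at which new arms have been taken. Regular policies thus correspond exactly to the deterministic rules of the renewal chain, and the first pull is the item assigned to state $0$.

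In the baseline, a new arm fails for the first time on its $k$-th pull with probability
$$\tfrac12\theta^{k-1}(1-\theta)=\rho^k\cdot q(1-q)^{k-1}.$$
Hence the policy corresponding to $\sigma$ first pulls arm $i$ in step $t$ with probability $\rho^ta_\sigma(i,t)$. This probability is unchanged if we fix the bias of arm $i$.

If a baseline arm is taken in step $t$, the expected payment from that step on is
$$U(t)=\sum_{k=0}^{T-t}\alpha_{t+k}\,(1-q\rho^{k+1}).$$
If this arm has bias $x$ instead, the expected payment is
$$K(t,x)=\sum_{k=0}^{T-t}\alpha_{t+k}\,x^{k+1}+\sum_{k=1}^{T-t}x^{k-1}(1-x)\,U(t+k).$$
The bias of an arm has no influence before its first pull. So (3.1) holds with equality for $R(t,x)=\rho^t(K(t,x)-U(t))$, which gives conditions (1) and (2) of Definition 3.5.

The polynomial $R(t,\cdot)$ has degree $T-t+1$ and leading coefficient $\rho^t\alpha_T\ne0$. Thus $1,R(T,\cdot),\dots,R(0,\cdot)$ have degrees $0,\dots,T+1$. Since $|X|\ge T+2$, they are linearly independent as functions on $X$. The equations defining each probe are therefore solvable.

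Finally, $V_0=U(0)$, and we can take $B=1+\sum_t\alpha_t$. Let $Q$ be a common denominator of the weights. Every $J_0(\pi)$ is an integer multiple of
$$\gamma=\big(Q\cdot2^n(1+1/q)^{T+1}\big)^{-1}.$$
All these data are computable in polynomial time, so Theorem 3.6 applies. ∎

### Proof of Theorem 4.5

Take $n=4T+2$ jobs and $X=\{1,\dots,2n\}$. Put $p=q/2$, $\mu(1)=1-p$ and $\mu(2)=p$. Jobs that start simultaneously are treated as being selected one after the other.

**Optimal baseline policies.** Fix the lengths of the jobs and the order in which they start. The *greedy* schedule starts each job at the first time, not before the preceding start, at which at most one earlier job is unfinished. Induction along the order gives two facts:

- no feasible schedule with this order starts any job earlier;
- greedy start times are non-decreasing in the lengths.

Both facts also hold when some jobs are already running.

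Under any policy, the lengths of baseline jobs, listed in starting order, are independent with distribution $\mu$. This is because a job is selected before anything about its length is observed. So the expected cost of the corresponding greedy schedule is the same for all policies. A policy attains this cost if it almost surely never idles while jobs are waiting, and exceeds it otherwise. The non-idling policies are therefore exactly the baseline-optimal ones.

**The chain.** Run such a policy on the baseline. Suppose it is about to select a job and $k$ jobs are unstarted. There are three possible situations.

- $\mathit{free}_k$: both machines are free.
- $\mathit{new}_k$: the other machine has received a job at this same time.
- $\mathit{old}_k$: the other machine's job has run for one time unit and has exactly one left.

The initial state is $\mathit{free}_n$. Put $p'=2p(1-p)$. For $k\ge2$ the transition probabilities are as follows.

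| from | to $\mathit{free}_{k-1}$ | to $\mathit{new}_{k-1}$ | to $\mathit{old}_{k-1}$ |
|---|---|---|---|
| $\mathit{free}_k$ | $0$ | $1$ | $0$ |
| $\mathit{new}_k$ | $1-p'$ | $0$ | $p'$ |
| $\mathit{old}_k$ | $1-p$ | $0$ | $p$ |

These probabilities remain valid conditioned on everything the policy has observed and selected.

Level $0$ consists of $\mathit{free}_n$ and $\mathit{new}_{n-1}$, both marked. For $1\le t\le T$ and $k=n-3t$, level $t$ consists of the states with index $k+1$, $k$ or $k-1$. Its marked states are $\mathit{old}_k$ and $\mathit{old}_{k-1}$. The remaining states, with indices $T,\dots,1$, have level $T+1$.

Conditions (1) and (2) of Definition 3.1 are immediate. For condition (3), distinguish the first state on level $t$.

- From $\mathit{free}_{k+1}$ we have $\Pr(N_t\ge1)=\mathbb EN_t=p'\le q$.
- From $\mathit{new}_{k+1}$ we have $\Pr(N_t\ge1)=p'$ and $\mathbb EN_t=p'(1+p)\le q$.
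- From $\mathit{old}_{k+1}$ we have $\mathbb EN_t=p+p^2\le q$.

The last case has conditional probability at most $q$. Hence $\Pr(N_t\ge1)\ge(1-q)p'\ge q-2q^2$, and we have a $(q,T)$-chain.

**The effect of one job.** Let $s$ have index $k$. Start a job of length $x$ in situation $s$, and schedule $k-1$ baseline jobs greedily after it. Let $K(s,x)$ be the expected sum of these $k$ completion times, measured from the current time. Put
$$R(s,x)=\sum_{x'}\mu(x')K(s,x')-K(s,x).$$

Let $\pi$ be baseline-optimal. Define $\sigma$ to draw the next job from its conditional distribution under $\pi$ in the baseline, given the states and jobs so far. By induction, $\sigma$ and $\pi$ produce the same joint distribution of states and jobs. In particular, $\sigma$ assigns $\mathrm{first}(\pi)$ on level $0$.

Fix the length of job $i$ to be $x$. This changes neither the distribution of the history at which $i$ is selected nor the completion times of the jobs selected before it. Condition on such a history, with state $s$. The later jobs have independent baseline lengths in starting order. By the comparison with the greedy schedule, job $i$ and the later jobs cost at least $K(s,x)$ in expectation, measured from the current time. In the baseline they cost exactly $\sum_{x'}\mu(x')K(s,x')$. Summing over histories gives (3.1).

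Conversely, let $\sigma$ be a deterministic rule. Consider the policy that never idles and follows $\sigma$ as long as its observations are consistent with the baseline. Afterwards it selects jobs in any order. This policy is baseline-optimal. Its schedule is always greedy, so (3.1) holds with equality.

**The probes.** Put $\Delta_s(x)=K(s,x+1)-K(s,x)-1$. This is the expected total delay of the later jobs when the length increases from $x$ to $x+1$. Define
$$\kappa(\mathit{new}_k)=2k-2\quad(k\ge2),\qquad\kappa(\mathit{old}_k)=2k-3\quad(k\ge3).$$
These numbers are pairwise distinct and lie between $2$ and $2n-2$. If all $k-1$ later jobs run on the other machine, then $\kappa(s)$ is the latest possible start time of the last one.

For $x\ge\kappa(s)$, lengthening the job delays nothing, so $\Delta_s(x)=0$. Now let $x=\kappa(s)-1$. With positive probability all other jobs involved have length $2$. The last job then starts at time $\kappa(s)-1$ if our job has length $x$, and at time $\kappa(s)$ if it has length $x+1$. Delays are never negative, so $\Delta_s(\kappa(s)-1)>0$.

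It follows that the functions $1$, $x$ and $K(s,x)$, for the states $s$ on which $\kappa$ is defined, are linearly independent on $X$. Indeed, suppose that
$$b_0+b_1x+\sum_sc_s\big(K(s,x)-x\big)=0\qquad\text{for all }x\in X.$$
Taking differences gives $b_1+\sum_sc_s\Delta_s(x)=0$. At $x=2n-1$ this yields $b_1=0$. Evaluating at $\kappa(s)-1$, in decreasing order of $\kappa(s)$, yields $c_s=0$ for all $s$. Hence also $b_0=0$.

The remaining states add no new functions. For states of index $1$ and for $\mathit{old}_2$, the function $K(s,x)-x$ is constant. For $k\ge2$, the function $K(\mathit{free}_k,x)-K(\mathit{new}_{k-1},x)$ is constant, since two jobs that start together can exchange roles. Moreover, $\mathit{free}_k$ and $\mathit{new}_{k-1}$ are either both unmarked or both marked on level $0$.

To obtain $d_t$, require it to be orthogonal to $1$ and $x$, and prescribe its inner products with $K(s,\cdot)$ for the states on which $\kappa$ is defined. The prescribed value is $-1$ if $s$ is marked on level $t$ and $0$ otherwise. By linear independence this system has a solution. All marked $\mathit{old}$ states have index at least $T+1\ge3$, so by the preceding paragraph the solution satisfies Definition 3.5(3) at every state.

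**Efficiency.** The numbers $K(s,x)$ and $V_0$ can be computed by dynamic programming over the number of unstarted jobs and the times at which the two machines become free. These times are at most $4n$. We can take $B=2n^3$. Since $1/p$ is an integer, every $J_0(\pi)$ is an integer multiple of $\gamma=p^n$. The ties are thus efficient, and Theorem 3.6 applies. ∎
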